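# Dynamic John Ellipsoids in High Dimensions against an Adaptive Adversary, and Lossless Dynamic Coresets

Claude

*Autonomous unpublished manuscript*

## Abstract

We study how to approximate the convex hull of a point set $P\subset\mathbb R^d$ under $n$ insertions and deletions when $d$ is large. We give fully dynamic algorithms whose approximation factor and worst-case update time are both $\mathrm{poly}(d,\log n)$. To our knowledge, this was previously possible only without deletions.

We maintain an ellipsoid that rounds $\mathrm{conv}(P\cup-P)$ within $O(\sqrt{d\Lambda})$, and one that rounds $\mathrm{conv}(P)$ within $O(d\Lambda)$, where $\Lambda=1+\log n/\log(d\log n)$. We also maintain a subset of $\tilde O(d)$ points that preserves the extent of $P$ in every direction within $(1+\varepsilon)\sqrt d$, matching the bound of John's theorem. The subset result follows from a general one: for problems that select $k$ points, every composable coreset can be made fully dynamic with no loss in its approximation factor. The algorithms withstand an adversary who sees all past random bits. For integer inputs we also give deterministic geometric algorithms. The main tool is a centerpoint taken in the space of ellipsoids.

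## 1 Introduction

John's theorem [Joh48] says that a convex body in $\mathbb R^d$ lies between two concentric copies of one ellipsoid whose sizes differ by a factor of $d$. For a symmetric body the factor is $\sqrt d$. Both factors are optimal. Such a *rounding* is a standard first step in sampling, volume estimation and convex optimization, and it is equivalent to optimal experimental design [KW60].

The few points that support the ellipsoid form a *coreset*. They approximate the extent of the data in all directions at once, and hence its width and its $\ell_\infty$ regression cost. We ask whether these objects can be maintained while points are inserted and deleted.

**Rounding problem.** A static rounding can be computed in time linear in the number of points and polynomial in $d$ [Kha96, KY05]. Streaming algorithms handle insertions at a logarithmic loss in the approximation [MMO22, WY22, MMO24]. They discard every point inside their current ellipsoid, so they cannot recover when a supporting point is deleted. Dynamic $\varepsilon$-kernels [AHV04, Cha09] allow deletions, but their size is exponential in $d$. These two lines of work leave the following question open.

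> Is there a fully dynamic rounding algorithm whose approximation factor and update time are both $\mathrm{poly}(d,\log n)$?

| Approximation | Update time | Deletions | Algorithm |
|---|---|---|---|
| $O(\sqrt{d\log\kappa})$ | $\mathrm{poly}(d)$ | No | [MMO22] |
| $O(\sqrt{d\log n})$, integer entries | $\mathrm{poly}(d,\log n)$ | No | [WY22] |
| $(1+\varepsilon)\sqrt d$ | at least exponential in $d$ | Yes | via [AHV04, Cha09] |
| $d^{O(j)}$ | $n^{1/j}\,\mathrm{poly}(d,j)$ | Yes | Merge-and-reduce |
| $O(\sqrt{d\Lambda})$ | $\mathrm{poly}(d,\log n)$ | Yes | **This paper** |

*Table 1: Rounding $\mathrm{conv}(P\cup-P)$. Here $\kappa$ is an aspect ratio. The first two algorithms use small space, whereas ours stores all points.*

**Coresets.** A coreset is *composable* if the union of the coresets of several parts approximates the union of the parts [IMMM14]. The usual way to make a coreset dynamic is a merge-and-reduce tree [BS80, AHV04, HK20], which pays the approximation factor once per level. This is harmless when the factor can be made $1+\varepsilon/\log n$. It is ruinous for directional extent, determinant maximization and metric diversity, where small coresets have factors bounded away from $1$.

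| Approximation | Update time | Algorithm |
|---|---|---|
| $\alpha^{j}$ | $n^{1/j}\,\mathrm{poly}(s,j)$ | Merge-and-reduce |
| $\alpha$ | $\mathrm{poly}(s,k,\log n)$ | **This paper** |

*Table 2: Dynamizing a polynomial-time $\alpha$-composable coreset of size $s$, for solutions of size $k$.*

**Adaptive adversary.** We use the *randomness-adaptive* adversary of Banihashem et al. [BGG+25], who chooses each update after seeing every random bit drawn so far. This adversary can delete the support of any ellipsoid that we compute. For the diameter problem, [BGG+25] defeat it by measuring distances from a centerpoint, which stays in the convex hull through many deletions. We carry this idea from one point to a whole ellipsoid.

### 1.1 Our Contribution

Theorems 1.1–1.3 hold at all times with probability at least $1-\delta$ against a randomness-adaptive adversary. All update times are worst-case.

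**Theorem 1.1.** *Let $b\ge2$ be even and let $L=\lceil\log_b n\rceil$. With update time $b^2\,\mathrm{poly}(d,1/\varepsilon,\log(n/\delta))$, one can maintain a point $z$ and origin-centered ellipsoids $E,E'$ such that*
$$z+\frac{E}{(1+\varepsilon)(d+1)L}\subseteq\mathrm{conv}(P)\subseteq z+E,\qquad \frac{E'}{\sqrt{(1+\varepsilon)dL}}\subseteq \mathrm{conv}(P\cup-P)\subseteq E'.$$
*If $P$ is full-dimensional, the volume of $E$ is at most $O(L)^{d/2}$ times that of the smallest ellipsoid enclosing $P$.*

Taking $b=2d\lceil\log n\rceil$ gives $L\le\Lambda$ and answers the question above. For coresets, the factor $L$ disappears.

**Theorem 1.2.** *With update time $\mathrm{poly}(d,1/\varepsilon,\log(n/\delta))$, one can maintain a set $Q\subseteq P$ of size $O(\varepsilon^{-2}d\log(2d)\log n\log(n/\delta))$ such that, for all $u\in\mathbb R^d$,*
$$\max_{p\in P}|\langle p,u\rangle|\le\sqrt{(1+\varepsilon)d}\;\max_{q\in Q}|\langle q,u\rangle| .$$

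For subsets of size $\mathrm{poly}(d,\log n)$, this factor is optimal up to $O(\sqrt{\log d})$; see Section 4. Theorem 1.2 is an instance of a black-box result.

**Theorem 1.3.** *Suppose that a family of $k$-selection problems has a deterministic $\alpha$-composable coreset of size $s$. Then one can maintain a set $Q\subseteq P$ of size $O(s(k+\log(n/\delta))\log n)$ whose optimum is within a factor $\alpha$ of the optimum of $P$, for all problems in the family. An update takes $\mathrm{poly}(s,k,\log(n/\delta))$ time, plus that many coreset computations on sets of that size.*

**Theorem 1.4.** *If all coordinates are integers in $[-\Delta,\Delta]$, then Theorems 1.1 and 1.2 hold for deterministic algorithms, with $\log(n\Delta)$ in place of $\log(n/\delta)$ in the update time and with $|Q|=O(d^2\log n)$.*

Our ellipsoids lose a factor $\sqrt\Lambda$ or $\Lambda$ against John's bounds, and we do not know whether this is necessary. The polynomials in $d$ have high degree and are not optimized.

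**Overview of our techniques.** Draw a small random group $G$ from a set $X$, and write its approximate John ellipsoid as a matrix $M(G)$. This ellipsoid contains most of $X$, but one deletion can invalidate it. We instead take a centerpoint $M$ of the *distribution* of $M(G)$.

A centerpoint lies in every convex set of large probability, and we use this twice.

- For a typical point $p$, almost all of the ellipsoids contain $p$. Containing $p$ is a convex condition on the matrix, so the ellipsoid of $M$ contains $p$.
- Whichever few points are deleted, almost all groups survive. So $M$ remains a convex combination of matrices of surviving groups.

The points outside the ellipsoid of $M$ pass to a smaller layer, and the layers are rebuilt in the background. Each point is approximated once, by its own layer, so errors do not multiply.

The use of depth against deletions, and of background recomputation, comes from [BGG+25]. The sampling lemma is due to Clarkson [Cla95] (see also [GW01]). Peeling a set into layers that tolerate deletions appears in Chan's dynamic coresets [Cha09]. Appendix A gives further credits, and Appendix B contains the proofs.

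### 1.2 Preliminaries

The stream starts from the empty set and has at most $n\ge4$ updates, where $n$ is known. We write $P_t$ for the set after update $t$, with $P_t=\emptyset$ for $t\le0$. A point is identified by its insertion time, so copies are distinct. We count real-RAM operations. Throughout, $\varepsilon\in(0,1/2]$ and $A=(1+\varepsilon)d$.

Let $h_P(u)=\max_{p\in P}|\langle p,u\rangle|$. For a positive semidefinite matrix $M$, let $\mathcal E(M)=\{M^{1/2}y:\|y\|\le1\}$. Its support function is $\sqrt{u^\top Mu}$, and $p\in\mathcal E(M)$ exactly when $pp^\top\preceq M$. Let $\mathcal M(P)=\mathrm{conv}\{pp^\top:p\in P\}$ be the set of second-moment matrices of distributions on $P$.

**Definition 1.5 (Design).** A matrix $M$ is a *$W$-design* of $P$ if $M\in\mathcal M(P)$ and $pp^\top\preceq WM$ for all $p\in P$.

**Definition 1.6 (Composable coreset).** A *$k$-selection problem* is given by a set function $f\ge0$, and its optimum is $\mathrm{OPT}_f(P)=\max\{f(S):S\subseteq P,\ |S|\le k\}$. Let $\mathrm{core}$ map every finite set to a subset of size at most $s$. It is an *$\alpha$-composable coreset* for a family of such problems if
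$$\mathrm{OPT}_f\Big(\bigcup_i X_i\Big)\le\alpha\cdot\mathrm{OPT}_f\Big(\bigcup_i\mathrm{core}(X_i)\Big)$$
for every $f$ in the family and all pairwise disjoint sets $X_1,X_2,\dots$

## 2 Robust representative of a convex hull

We start from the static algorithm of [Kha96, KY05]. We need one extra property: removing a point that the algorithm never selects does not change its output.

**Lemma 2.1.** *A deterministic procedure maps each nonempty finite $G\subset\mathbb R^d$ to a subset $\mathrm{core}(G)$ of size at most $s=O(\varepsilon^{-2}d\log(2d))$ and a matrix $M(G)\in\mathcal M(\mathrm{core}(G))$, in time $|G|\,\mathrm{poly}(d,1/\varepsilon)$, such that:*

*(a) $M(G)$ is an $A$-design of $G$;*

*(b) if $\mathrm{core}(G\cup\{p\})\subseteq G$, then $M(G\cup\{p\})=M(G)$.*

The next definition and lemma apply to any map $\mathrm{core}$ that selects at most $s$ points.

**Definition 2.2 (Absorption).** A set $G$ *absorbs* $p$ if $\mathrm{core}(G\cup\{p\})\subseteq G$. Given a set $X$ and a group size $g<|X|$, let $\beta(p)$ be the probability that a uniformly random $g$-subset of $X$ does not absorb $p$.

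**Lemma 2.3.** *The average of $\beta(p)$ over $p\in X$ is at most $s/(g+1)$.*

Call $X'\subseteq X$ *$\lambda$-large* if $|X\setminus X'|\le2|X|/\lambda$.

**Definition 2.4 (Robust representative).** A matrix $M$ is a *$\lambda$-robust representative* of $C\subseteq X$ if $pp^\top\preceq AM$ for all $p\in C$, and $M\in\mathcal M(X')$ for every $\lambda$-large $X'\subseteq X$.

The second condition covers all large subsets at once. It therefore holds even if the deletions are chosen after $M$ is revealed.

### 2.1 Robust representatives and centerpoints

A point $y$ has *depth at least $\theta$* for a random vector $Y$ if every closed halfspace containing $y$ contains $Y$ with probability at least $\theta$.

**Lemma 2.5.** *Let $Y$ take finitely many values, and let $y$ have depth at least $\theta$ for $Y$. If an event has probability greater than $1-\theta$, then $y$ lies in the convex hull of the values that $Y$ takes on that event.*

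**Theorem 2.6 ([CEM+96, HJ20]).** *There are a constant $c_0\in(0,1]$ and a Monte Carlo algorithm with the following guarantee. Given $N$ distinct points in $\mathbb R^D$ and $\varphi>0$, it runs in time $\mathrm{poly}(N,D,\log(1/\varphi))$. With probability at least $1-\varphi$, it returns a point of depth at least $c_0/D^2$ for the uniform distribution on the input.*

Applying this to the matrices $M(G)$ gives our main lemma.

**Lemma 2.7.** *For each $b\ge2$ there is $\lambda=b\cdot\mathrm{poly}(d,1/\varepsilon)$ with the following property. Given a set $X$ of $m\ge\lambda$ points and $\varphi>0$, one can compute in time $m\cdot\mathrm{poly}(d,1/\varepsilon,\log(1/\varphi))$ a set $U\subseteq X$ with $|U|\le m/(2b)$ and a matrix $M$. With probability at least $1-\varphi$, $M$ is a $\lambda$-robust representative of $X\setminus U$.*

### 2.2 Robust representatives without randomness

For bounded coordinates, we can replace the centerpoint by a weighted sum in which no single point matters much.

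**Lemma 2.8.** *Suppose that all coordinates lie in $[-\Delta,\Delta]$, where $\Delta\ge1$, and let $\xi\in(0,1]$. For each $b\ge2$ there is $\lambda=b\cdot\mathrm{poly}(d,1/\varepsilon,\log(2\Delta/\xi))$ with the following property. Given a set $X$ of $m\ge\lambda$ points, one can deterministically compute in time $m\cdot\mathrm{poly}(d,1/\varepsilon,\log(2\Delta/\xi))$ a set $U\subseteq X$ with $|U|\le m/(2b)$ and weights $w_q\ge0$ of sum at most $1$, such that*
$$pp^\top\preceq(1+4\varepsilon)d\,\Big(\xi I+\sum_{q\in X'}w_q\,qq^\top\Big)$$
*for all $p\in X\setminus U$ and all $\lambda$-large $X'\subseteq X$.*

## 3 Dynamic algorithm for the rounding problem

All our algorithms use the same rebuilding schedule.

**Definition 3.1 (Filter).** Let $\lambda\ge2$. A *$(b,\lambda)$-filter of cost $F\ge1$* takes a set $X$ with $|X|\ge\lambda$ and runs in time $F|X|$. It returns a set $U\subseteq X$ with $|U|\le|X|/(2b)$, together with a *summary*. The summary may be a data structure that processes each deletion from $X$ in time $F$.

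Level $\ell\in\{1,\dots,L\}$ has period $\tau_\ell=b^\ell$. For each multiple $e$ of $\tau_\ell$ with $0\le e\le n$, it has a *version* $(\ell,e)$, which is *current* during the times $[e,e+\tau_\ell)$. The *snapshot time* of this version is $a=e-\tau_\ell$. Its *parent* is the version of level $\ell+1$ that is current at time $e$.

A version with $a\le0$ has $X=U=\emptyset$. This includes all versions of level $L$. Every other version is prepared as follows.

**Algorithm 1: PrepareVersion$(\ell,e)$**

1. During updates $a+1,\dots,a+\tau_\ell/2$, in equal shares of work:
   - Let $X$ consist of the points of $P_a$ that are in the parent's set $U$ or were inserted after the parent's snapshot time.
   - If $|X|\le\lambda\tau_\ell$, set $U=X$. Otherwise run the filter on $X$, and call the version a *layer*.
2. At update $a+\tau_\ell/2+i$, for $i=1,\dots,\tau_\ell/2$, pass to the summary any deletions from $X$ made in updates $a+2i-1$ and $a+2i$.
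3. While the version is current, pass each new deletion from $X$ to the summary at once.

At time $t$, the *buffer* $B$ consists of the points of $P_t$ that are in the set $U$ of the current level-1 version or were inserted after its snapshot time.

**Lemma 3.2.** *Algorithm 1 has worst-case update time $O(Lb\lambda F)$. It calls the filter at most $n$ times, and the input of a call is fixed before the random bits of that call are drawn. At every time $t$:*

*(a) there are at most $L-1$ current layers, and $|B|\le2b\lambda$;*

*(b) in each current layer, $X\cap P_t$ is a $\lambda$-large subset of $X$, and the summary has received all deletions from $X$;*

*(c) every point of $P_t\setminus B$ lies in $X\setminus U$ for some current layer.*

We use Lemma 2.7 as the filter. After each update, we output the average of the matrices of the current layers and, if $B\neq\emptyset$, the matrix $M(B)$.

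**Lemma 3.3.** *With probability at least $1-\delta$, the output is an $(AL)$-design of $P_t$ whenever $P_t\neq\emptyset$. The worst-case update time is $b^2\,\mathrm{poly}(d,1/\varepsilon,\log(n/\delta))$.*

The passage from designs to ellipsoids is classical.

**Lemma 3.4.** *(a) If $M$ is a $W$-design of $P$, then $\mathcal E(M)\subseteq\mathrm{conv}(P\cup-P)\subseteq\sqrt W\,\mathcal E(M)$.*

*(b) From a $W$-design of $\{(p,1):p\in P\}$ one can read off a point $z$ and an ellipsoid $E$ with $z+E/W\subseteq\mathrm{conv}(P)\subseteq z+E$. If $P$ is full-dimensional, the volume of $E$ is at most $(W/d)^{d/2}$ times that of any ellipsoid enclosing $P$.*

Theorem 1.1 follows by running the algorithm on $P$ and on the lifted points $(p,1)$, each with failure probability $\delta/2$. Using Lemma 2.8 as the filter gives the next lemma.

**Lemma 3.5.** *For integer coordinates in $[-\Delta,\Delta]$, a deterministic algorithm maintains a $((1+7\varepsilon)dL)$-design of $P_t$ and a set $Q\subseteq P_t$ of size $O(d^2L)$ with $h_{P_t}(u)^2\le(1+7\varepsilon)d\,h_Q(u)^2$ for all $u$. Its worst-case update time is $b^2\,\mathrm{poly}(d,1/\varepsilon,\log(n\Delta))$.*

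Theorem 1.4 follows after rescaling $\varepsilon$, with $b=2$ for the coreset.

## 4 Dynamic algorithm for composable coresets

Now let $\mathrm{core}$ be any deterministic $\alpha$-composable coreset of size $s$. Here the robust representative of a layer is its uniform distribution: a point that most groups absorb is still absorbed by many groups after a few deletions. Set
$$b=2,\qquad g=32s,\qquad \rho=\max\{4k,\lceil8\ln(2n^2/\delta)\rceil\},\qquad\lambda=16L\rho g^2 .$$

**Static filter.** For each $p\in X$, estimate $\beta(p)$ from $\lceil128\ln(4n^2/\delta)\rceil$ independent random $g$-subsets of $X$. Let $U$ be the set of points whose estimate exceeds $3/16$. If $|U|>|X|/4$, truncate $U$ to $\lfloor|X|/4\rfloor$ points. The summary is a balanced search tree on the surviving points of $X$.

**Robust dynamization.** Run Algorithm 1 with this filter. After each update, draw $\rho$ groups from each current layer, one at a time and with fresh random bits. Each group is a uniformly random $g$-subset of those points of $X\cap P_t$ that have not yet been drawn in this update, from any layer. Let $R$ be the union of all groups, and output
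$$Q=R\cup\mathrm{core}(B\setminus R).$$

**Lemma 4.1.** *With probability at least $1-\delta$, at every time $t$, each point of $P_t\setminus B$ is absorbed by at least $k$ of the groups drawn at time $t$.*

**Lemma 4.2.** *If the conclusion of Lemma 4.1 holds, then $\mathrm{OPT}_f(P_t)\le\alpha\,\mathrm{OPT}_f(Q)$ for every $f$ in the family.*

Since $|Q|\le L\rho g+s$, Theorem 1.3 follows from Lemmas 3.2, 4.1 and 4.2.

**Directional extent.** Take $k=1$ and $f_u(\{p\})=|\langle p,u\rangle|$. Lemma 2.1 gives $h_G(u)^2\le A\,u^\top M(G)u\le A\,h_{\mathrm{core}(G)}(u)^2$. So its coreset is $\sqrt A$-composable for this family, which proves Theorem 1.2.

Applied to the points $(p,1)$, Theorem 1.2 approximates $\max_p|\psi(p)|$ for every affine function $\psi$. It therefore approximates every directional width within $\sqrt{(1+\varepsilon)(d+1)}$. Following Barvinok [Bar14], we may instead lift $p$ to its $\binom{d+j}{j}$ monomials of degree at most $j$, in which $\psi(p)^j$ is linear. With $\varepsilon=1/2$, the factor becomes
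$$\Big(\tfrac32\tbinom{d+j}{j}\Big)^{1/(2j)}\le3\sqrt{1+d/j},$$
and the update time is polynomial in $\binom{d+j}{j}$ and $\log(n/\delta)$.

The dependence on $d$ is nearly optimal. Let $P$ be a $1$-net of the unit sphere with at most $3^d$ points, so that $h_P(u)\ge1/2$ for all unit $u$. If $Q\subseteq P$ achieves a factor $\tau$, then the caps $\{u:|\langle q,u\rangle|\ge1/(2\tau)\}$, for $q\in Q$, cover the sphere. The standard bound on the measure of a cap [Bal97] gives $2|Q|e^{-d/(8\tau^2)}\ge1$. Hence $\tau=\Omega(\sqrt{d/\log d})$ when $|Q|=\mathrm{poly}(d,\log|P|)$.

**Other problems.** Deterministic composable coresets of size $k$ are known with factor $O(1)$ for remote-edge and remote-clique diversity in any metric [IMMM14], and with factor $O(k)^{2k}$ for determinant maximization [MIOR19]. Theorem 1.3 maintains coresets with the same factors under insertions and deletions.

## A Further related work

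Dynamic algorithms in high dimensions have mostly concerned diameter, farthest neighbors and enclosing balls [BGG+25, HM26]. A recent deterministic structure maintains an approximate enclosing ball with $O(d\varepsilon^{-3}\log n)$ worst-case update time [MEB26]. These results describe the largest extent of the data. A rounding must also be accurate in the thinnest direction.

For insertion-only streams, [AS15] prove lower bounds for width, and [MMO24] round general polytopes within $O(d\log\kappa)$.

Discarding the points that a random sample makes redundant is the sample-and-prune method of [KMVV15]. Related layerings are used for dynamic submodular maximization against an oblivious adversary [LMN+20]. Our filter tests a point against the distribution of samples, so there is no particular sample for the adversary to destroy. Shrinking far points, as in Lemma 2.8, is the idea behind robust M-estimators of scatter [Mar76]. Algorithm 1 is a form of background rebuilding [Ove83].

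## B Missing Proofs

### B.1 Robust representative

We use the following estimate twice. Let $\varepsilon\le1/2$, $r\ge1$ and $\eta=\varepsilon/(2r)$. Since $\ln(1+x)\ge x-x^2/2$ and $\varepsilon(1+\varepsilon)/2\le3\varepsilon/4$,
$$\ln\frac{1+\eta(1+\varepsilon)r}{(1+\eta)^r}\ge\frac{\varepsilon(1+\varepsilon)}2-\frac{9\varepsilon^2}{32}-\frac\varepsilon2\ge\frac{\varepsilon^2}5.\tag{1}$$

**Proof of Lemma 2.1.** Break all ties by identifier. If every point of $G$ is zero, select one point and return $M=0$.

Otherwise, repeatedly select the point farthest from the span of the points selected so far, until they span $G$. Call these points $v_1,\dots,v_r$, and set $M=\frac1r\sum_iv_iv_i^\top$. From now on, work inside their span. While the largest value of $p^\top M^{-1}p$ over $G$ exceeds $(1+\varepsilon)r$, select the maximizer $p$ and replace $M$ by $(M+\eta pp^\top)/(1+\eta)$, where $\eta=\varepsilon/(2r)$. On termination, (a) holds because $r\le d$.

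To bound the number of steps, let $\sigma_i$ be the distance from $v_i$ to the span of $v_1,\dots,v_{i-1}$. In the Gram–Schmidt basis, the $i$-th coordinate of every point of $G$ is at most $\sigma_i$ in absolute value. By Hadamard's inequality, every matrix in $\mathcal M(G)$ has determinant at most $\prod_i\sigma_i^2$. The initial determinant is $r^{-r}\prod_i\sigma_i^2$. A step multiplies it by $(1+\eta\,p^\top M^{-1}p)/(1+\eta)^r$, which is at least $e^{\varepsilon^2/5}$ by (1). So there are at most $5\varepsilon^{-2}r\ln r$ steps.

For (b), suppose that the run on $G\cup\{p\}$ selects only points of $G$. Each selected maximizer is then also the maximizer over $G$, and each stopping condition also holds for $G$. The two runs therefore return the same matrix. ∎

**Proof of Lemma 2.3.** Choose $p\in X$ and a $g$-subset $G$ independently and uniformly. If $p\in G$, then $G$ absorbs $p$. Conditioned on $p\notin G$ and on the set $S=G\cup\{p\}$, the point $p$ is uniform in $S$. It fails to be absorbed exactly when $p\in\mathrm{core}(S)$, which has probability at most $s/(g+1)$. ∎

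**Proof of Lemma 2.5.** Otherwise, some closed halfspace contains $y$ and is disjoint from that convex hull. It contains $Y$ only when the event fails, so it has probability less than $\theta$. This contradicts the depth of $y$. ∎

**Proof of Lemma 2.7.** Set
$$D=\tfrac{d(d+1)}2+1,\qquad\theta=\frac{c_0}{2D^2},\qquad g=\lceil2bs/\theta\rceil,\qquad\lambda=\lceil3g/\theta\rceil .$$
Let $G$ be a uniformly random $g$-subset of $X$, and view $Y=M(G)$ as a vector in $\mathbb R^{D-1}$.

*Finding a deep matrix.* Draw $N=\mathrm{poly}(D,\log(1/\varphi))$ independent copies $Y_1,\dots,Y_N$ of $Y$. By [VC71], with probability at least $1-\varphi/2$, the empirical frequency of every closed halfspace is within $\theta$ of its probability.

Apply Theorem 2.6, with failure probability $\varphi/2$, to the distinct points $(Y_i,i)\in\mathbb R^D$. Let $M$ be the result without its last coordinate. If the algorithm succeeds, every closed halfspace containing $M$ contains at least $2\theta N$ of the $Y_i$. So with probability at least $1-\varphi$, the matrix $M$ has depth at least $\theta$ for $Y$.

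Let $U=\{p\in X:pp^\top\not\preceq AM\}$, truncated to $\lfloor m/(2b)\rfloor$ points if it is larger. The time bound holds because $g\le m$. For the rest of the proof, assume that $M$ has depth at least $\theta$.

*Most points are covered.* Suppose that $\beta(p)<\theta$. By Lemma 2.5, $M$ is a convex combination of matrices $M(G)$ for which $G$ absorbs $p$. Each of them satisfies $pp^\top\preceq A\,M(G)$ by Lemma 2.1, so $pp^\top\preceq AM$. By Lemma 2.3 and Markov's inequality, at most $ms/((g+1)\theta)\le m/(2b)$ points have $\beta(p)\ge\theta$. Hence no truncation occurs, and every point of $X\setminus U$ is covered.

*Robustness.* Let $X'$ be $\lambda$-large. Then $\Pr[G\not\subseteq X']\le2g/\lambda<\theta$. By Lemma 2.5, $M\in\mathrm{conv}\{M(G):G\subseteq X'\}\subseteq\mathcal M(X')$. ∎

**Proof of Lemma 2.8.** Let $\eta=\varepsilon/(2d)$ and $M_0=\xi I$. In round $i=0,1,\dots$, let
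$$O_i=\{p\in X:p^\top M_i^{-1}p>A\}.$$
If $|O_i|\le m/(2b)$, stop and set $T=i$ and $U=O_i$. Otherwise, set $\gamma_{i,p}=A/(p^\top M_i^{-1}p)<1$ for $p\in O_i$, and let
$$Y_i=\frac1{|O_i|}\sum_{p\in O_i}\gamma_{i,p}\,pp^\top,\qquad M_{i+1}=\frac{M_i+\eta Y_i}{1+\eta}.$$

*Number of rounds.* We have $\mathrm{tr}(M_i^{-1}Y_i)=A$, and $\det(I+Z)\ge1+\mathrm{tr}\,Z$ for $Z\succeq0$. So by (1), each round raises $\ln\det M_i$ by at least $\varepsilon^2/5$. Since $M_i\preceq d\Delta^2I$ for all $i$,
$$T\le T_0:=1+\lceil5\varepsilon^{-2}d\ln(d\Delta^2/\xi)\rceil .$$

*Weights.* Unrolling the recursion gives
$$M_T=(1+\eta)^{-T}\xi I+\sum_{p\in X}w_p\,pp^\top,\qquad w_p=\sum_{i<T:\ p\in O_i}\frac{\eta\,\gamma_{i,p}}{(1+\eta)^{T-i}\,|O_i|}.$$
The weights sum to at most $\sum_{i<T}\eta(1+\eta)^{-(T-i)}\le1$.

*Robustness.* For $i<T$ and $p\in O_i$, we have $\gamma_{i,p}pp^\top\preceq AM_i$ and $(1+\eta)^{-(T-i)}M_i\preceq M_T$. Also $|O_i|>m/(2b)$ and $\eta A\le1$. Therefore $w_p\,pp^\top\preceq(2bT_0/m)M_T$ for every $p$.

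Take $\lambda=\lceil4bT_0/\varepsilon\rceil$. The points outside a $\lambda$-large set $X'$ then contribute at most $\varepsilon M_T$ in total, so
$$(1-\varepsilon)M_T\preceq\xi I+\sum_{q\in X'}w_q\,qq^\top .$$
Each $p\in X\setminus U$ satisfies $pp^\top\preceq AM_T$, and $A/(1-\varepsilon)\le(1+4\varepsilon)d$. ∎

### B.2 Rounding

**Proof of Lemma 3.2.** *Sizes.* We show by downward induction on $\ell$ that every version has $|U|\le\lambda\tau_\ell$. This is clear for empty versions, and so for level $L$.

The snapshot time of a version is at least that of its parent, and exceeds it by at most $2\tau_{\ell+1}$. Thus $|X|\le(\lambda+2)\tau_{\ell+1}\le2b\lambda\tau_\ell$. If the filter is run, then $|U|\le|X|/(2b)\le\lambda\tau_\ell$. If it is not, the bound holds by definition.

The current level-1 snapshot is less than $2b$ updates old, so $|B|\le\lambda b+2b\le2b\lambda$. Level $L$ has no layers. This proves (a).

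*Timing.* Let the parent of $(\ell,e)$ be $(\ell+1,e')$. The parent's set $U$ is ready by time $e'-\tau_{\ell+1}/2\le e-\tau_\ell=a$. We store the insertion and deletion time of each point, so membership in $P_a$ can be tested later. Hence $X$ is determined at time $a$, before the filter draws any bits.

Step 1 spreads $O(b\lambda\tau_\ell F)$ work over $\tau_\ell/2$ updates. Step 2 replays only updates that have already occurred, because $2i\le\tau_\ell/2+i$, and it catches up at time $e$. Each level has one current version and at most one in preparation. The buffer is recomputed in $O(b\lambda)$ time. This gives the update time. The number of filter calls is at most $\sum_\ell n/\tau_\ell\le n$.

*Part (b).* Fewer than $2\tau_\ell$ updates have occurred since the snapshot of a current layer, and the layer has $|X|>\lambda\tau_\ell$. Steps 2 and 3 keep its summary up to date.

*Part (c).* Since $\tau_\ell$ divides $\tau_{\ell+1}$, the current version of level $\ell+1$ is the parent of the current version of level $\ell$. Call $p\in P_t$ *pending at level $\ell$* if it lies in the set $U$ of the current version of that level, or was inserted after that version's snapshot time.

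Every point is pending at level $L$, and the points pending at level $1$ form $B$. So for $p\notin B$ there is a level $\ell$ such that $p$ is pending at level $\ell+1$ but not at level $\ell$. Then $p$ was inserted by the snapshot time $a$ of level $\ell$. It is still present at time $t\ge a$, so $p\in P_a$, and therefore $p\in X$. As $p\notin U$, this version is a layer. ∎

**Proof of Lemma 3.3.** Use $\varphi=\delta/n$. Whether a filter call succeeds depends only on its input and its own random bits, and the input is fixed before those bits are drawn. So each call fails with probability at most $\varphi$, whatever the adversary does. Assume that all calls succeed, which has probability at least $1-\delta$.

By Lemma 3.2(b) and Definition 2.4, the matrix of each current layer lies in $\mathcal M(X\cap P_t)\subseteq\mathcal M(P_t)$. So does $M(B)$, and hence so does the average $M$ of these at most $L$ matrices. By Lemma 3.2(c), each $p\in P_t$ satisfies $pp^\top\preceq AM'$ for one of the averaged matrices $M'$. Since $M'\preceq LM$, we get $pp^\top\preceq AL\,M$.

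The time bound follows from Lemmas 2.1, 2.7 and 3.2. ∎

**Proof of Lemma 3.4.** (a) For every $u$ we have $u^\top Mu\le h_P(u)^2\le W\,u^\top Mu$. The inclusions follow by comparing support functions.

(b) The design is the second-moment matrix of $(q,1)$ for a random point $q\in P$. It therefore determines the mean $z$ and the covariance $\Sigma$ of $q$. Let $E=\sqrt W\,\mathcal E(\Sigma)$.

Fix $u$, and let $\sigma^2=u^\top\Sigma u$. Testing the design inequality on the vector $(u,-\langle u,z\rangle)$ gives $|\langle p-z,u\rangle|\le\sqrt W\sigma$ for all $p\in P$. Hence $P\subseteq z+E$.

Next let $Z=\langle q-z,u\rangle$ and $h=\max_{p\in P}\langle p-z,u\rangle\ge0$. Then $-\sqrt W\sigma\le Z\le h$ and $\mathbb E Z=0$, so
$$0\le\mathbb E\big[(h-Z)(Z+\sqrt W\sigma)\big]=h\sqrt W\sigma-\sigma^2 .$$
Thus $h\ge\sigma/\sqrt W$ for every $u$, which means $z+E/W\subseteq\mathrm{conv}(P)$.

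Finally, suppose that $E^*=\{x:(x-y)^\top J(x-y)\le1\}$ contains $P$. Taking the expectation over $q$ gives $\mathrm{tr}(J\Sigma)\le1$, so $\det(J\Sigma)\le d^{-d}$ by the AM–GM inequality. Therefore $\mathrm{vol}(E)/\mathrm{vol}(E^*)=W^{d/2}\sqrt{\det(J\Sigma)}\le(W/d)^{d/2}$. ∎

**Proof of Lemma 3.5.** Let $\zeta=(d\Delta)^{-2d}$, and use the filter of Lemma 2.8 with $\xi=\varepsilon\zeta/(6d^2)$.

*Summaries.* The summary of a layer is a balanced binary tree over $X$. Each node stores at most $d(d+1)/2+1$ reweighted surviving points from its subtree. They have the same total weight, and the same sum $\sum w_qqq^\top$, as all surviving points of the subtree. By Carathéodory's theorem, such a list can be computed from the lists of the two children in $\mathrm{poly}(d)$ time. So a deletion costs $\mathrm{poly}(d)\log n$.

The root of the layer at level $\ell$ represents $H_\ell=\sum_{q\in X\cap P_t}w_qqq^\top$. Let $H_0=M(B)$, represented by a list of the same size, or $H_0=0$ if $B$ is empty. Let $Q$ be the union of these lists. Each list has total weight at most $1$.

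Lemmas 2.1, 2.8 and 3.2 give, for every $u$,
$$h_{P_t}(u)^2\le(1+4\varepsilon)d\,\Big(\max_\ell u^\top H_\ell u+\xi\|u\|^2\Big).\tag{2}$$

*Removing the additive term.* Let $V$ be the span of $P_t$. The case $V=\{0\}$ is trivial, so choose a basis $v_1,\dots,v_r$ of $V$ from $P_t$. The matrix $\sum_iv_iv_i^\top$ has integer entries and trace at most $d^2\Delta^2$. The product of its nonzero eigenvalues is a positive integer, so each of them is at least $\zeta$. Hence $h_{P_t}(u)^2\ge\zeta\|u\|^2/d$ for $u\in V$.

Since $1+4\varepsilon\le3$, the additive term in (2) is at most $(\varepsilon/2)h_{P_t}(u)^2$ for $u\in V$. It follows that
$$h_{P_t}(u)^2\le(1+7\varepsilon)d\,\max_\ell u^\top H_\ell u .\tag{3}$$
Both sides depend only on the projection of $u$ onto $V$, so (3) holds for all $u$.

*Conclusion.* We have $u^\top H_\ell u\le h_Q(u)^2$, so (3) proves the claim about $Q$. Let $\omega\le L$ be the total weight of all the lists, which is positive by (3). Then $\omega^{-1}\sum_\ell H_\ell$ lies in $\mathcal M(P_t)$, and by (3) it is a $((1+7\varepsilon)dL)$-design. The update time follows from Lemma 3.2, because $\log(1/\xi)=O(d\log(d\Delta/\varepsilon))$. ∎

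### B.3 Composable coresets

**Proof of Lemma 4.1.** *The filter.* By Hoeffding's inequality, an estimate of $\beta(p)$ is off by more than $1/16$ with probability at most $\delta/(2n^2)$. There are at most $n^2$ estimates, each for an input fixed in advance. So all are accurate with probability at least $1-\delta/2$.

Consider a call with accurate estimates. Every point placed in $U$ has $\beta(p)>1/8$. By Lemma 2.3 there are at most $8|X|s/(g+1)\le|X|/4$ such points, so no truncation occurs. Every point of $X\setminus U$ has $\beta(p)\le1/4$.

*The output.* Fix a time $t$, and condition on everything before the groups of time $t$ are drawn. Suppose that the current layers had accurate estimates. Let $p\in P_t\setminus B$, and choose a current layer with $p\in X\setminus U$, which exists by Lemma 3.2(c). Write $m=|X|\ge\lambda$.

Given all earlier draws, the next group from this layer is a uniform $g$-subset of $X$ conditioned to avoid the deleted and the already drawn points. There are at most $2m/\lambda+L\rho g$ such points. An unconditioned $g$-subset meets them with probability at most
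$$\frac{2g}\lambda+\frac{L\rho g^2}\lambda\le\frac14 .$$
So the next group absorbs $p$ with probability at least $1-\beta(p)-1/4\ge1/2$.

The number of absorbing groups thus dominates a binomial variable with parameters $\rho$ and $1/2$. It is less than $\rho/4$ with probability at most $e^{-\rho/8}\le\delta/(2n^2)$, and $\rho/4\ge k$. A union bound over at most $n$ times and $n$ points completes the proof. ∎

**Proof of Lemma 4.2.** Let $S\subseteq P_t$, with $|S|\le k$, attain $\mathrm{OPT}_f(P_t)$. Each $p\in S\setminus(B\cup R)$ has at least $k$ absorbing groups, so we can greedily assign distinct absorbing groups $G_p$ to these points. Consider the following parts:

- $G_p\cup\{p\}$, for each $p\in S\setminus(B\cup R)$;
- $\{q\}$, for each $q\in S\cap R$ that lies in no assigned group;
- $B\setminus R$.

The groups are pairwise disjoint subsets of $R$, so the parts are pairwise disjoint. Their union contains $S$. The coreset of each part lies in $Q$; for the first kind this holds because $\mathrm{core}(G_p\cup\{p\})\subseteq G_p\subseteq R$. Definition 1.6 now gives
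$$\mathrm{OPT}_f(P_t)=f(S)\le\alpha\,\mathrm{OPT}_f(Q).\qquad∎$$
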